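\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{center}
{\LARGE\bf The exponents of directed polymers converge to their\\[1mm] mean-field values in high dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}{\small {\bf Abstract:}
A polymer on a disordered tree has fluctuation exponent zero at every temperature. We show that polymers in $\R^d$ approach this mean-field behaviour as the dimension grows. For the Brownian polymer in a Gaussian disorder which is white in time and of finite range in space, or equivalently for the KPZ equation driven by such a noise, the fluctuation exponent is at most $Cd^{-1/6}$. The constant $C$ is absolute and the bound holds at all temperatures. It follows that the wandering exponent tends to $1/2$, and that the freezing of fractional moments known from the tree persists up to an order which diverges with~$d$. The proof is an induction over scales. It rests on the fact that a change of measure with entropy much smaller than $d$ is almost invisible in a random direction.}
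\end{quote}

\section{Introduction and main results}

This paper concerns the sense in which the polymer on a disordered tree, due to Derrida and Spohn~\cite{DS88}, is the mean-field limit of the directed polymer in a random environment. On the tree the low temperature phase is understood in great detail. M\"orters and Ortgiese~\cite{MO08}, for example, identify the smallest sets of paths which carry the free energy, and point out how much less is known in finite dimensions. A basic question behind this comparison is whether the scaling exponents in a large but fixed dimension are close to those of the tree. We prove that they are, for the Brownian polymer in a Gaussian disorder. For background on directed polymers see~\cite{Co17}.
\smallskip

To define the model, let $d\ge1$ and let the \emph{disorder} $\V$ be a Gaussian white noise on $[0,\infty)\times\R^d$, with law $\p$ and expectation $\E$. Fix a bounded measurable function $\kappa\colon\R^d\to\R$ which vanishes outside the ball of radius $r$ around the origin. A \emph{polymer} of length $n>0$ is a continuous path $S\colon[0,n]\to\R^d$, and its weight is
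\[ H_n(S)=\int_{[0,n]\times\R^d}\kappa(x-S_t)\,\V(dt,dx). \]
Writing $\mathbf P$ for the law of a Brownian motion started at the origin, the \emph{partition function} and the \emph{polymer measure} at inverse temperature $\beta>0$ are
\[ Z_n=\int e^{\beta H_n(S)}\,\mathbf P(dS),\qquad \mu_n(dS)=\frac1{Z_n}\,e^{\beta H_n(S)}\,\mathbf P(dS), \]
see~\cite{RT05}. For smooth $\kappa$, and up to a deterministic term, $\log Z_n$ has the law of the height at time $n$ in the KPZ equation~\cite{KPZ86} with flat initial condition and noise smoothed in space by~$\kappa$. By Jensen's inequality $\E\log Z_n$ is non-negative and superadditive, so the \emph{free energy}
\[ \phi(\beta)=\lim_{n\to\infty}\frac1n\,\E\log Z_n=\sup_{n>0}\frac1n\,\E\log Z_n \]
exists.
\smallskip

We recall what is expected and what is known. If $d\ge3$ and $\beta$ is small, the model is in the \emph{weak disorder} phase, where $\log Z_n$ has bounded fluctuations and the polymer is diffusive. In the \emph{strong disorder} phase one expects that $\log Z_n$ fluctuates on a scale $n^\chi$ and that $|S_n|$ is of order $n^\xi$, for exponents which depend only on $d$ and satisfy $\chi=2\xi-1$. On the tree, $\log Z_n-n\phi(\beta)$ is at most of logarithmic order at all temperatures~\cite{HS09}. The mean-field values are therefore $\chi=0$ and $\xi=1/2$.

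For $d=1$ the predicted values are $\chi=1/3$ and $\xi=2/3$, and their dependence on $d$ has been debated since the 1980s. Kardar and Zhang~\cite{KZ87} suggested that they are the same in every dimension. Kim and Kosterlitz~\cite{KK89} proposed $\chi=1/(d+2)$, while others argue that $\chi=0$ above a finite critical dimension, see~\cite{LK97} and the discussion in~\cite{Al23}. The standard rigorous bounds are $\chi\le1/2$ and $\xi\le3/4$, see~\cite{Me04,CY05}. The method of Benjamini, Kalai and Schramm~\cite{BKS03} gains a logarithm in the variance~\cite{AZ13,GK22}. A small power has recently been gained for rotationally invariant first-passage percolation by Basu, Sidoravicius and Sly~\cite{BSS26}, see also~\cite{AB26}. Ben Arous and Kivimae~\cite{BK26} study wandering exponents in a regime where the dimension is sent to infinity first. To our knowledge, no published result shows that $\chi$ is small in a large fixed dimension. This is the content of our first main result.

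\begin{thm}\label{main}
There are an absolute constant $C$ and numbers $\chi_d\in(0,\frac12]$, depending only on $d$, with
\[ \chi_d\le C\,d^{-1/6}, \]
such that the following holds. For all $d$, $\kappa$ and $\beta$ there exists $K<\infty$ with
\[ \E\exp\Big(\frac{|\log Z_n-\E\log Z_n|}{K\,n^{\chi_d}}\Big)\le2\qquad\mbox{for all }n\ge1. \]
In particular $\operatorname{Var}(\log Z_n)=O(n^{2\chi_d})$. The same is true for the polymer pinned at $S_n=0$.
\end{thm}

\begin{rem}\ \\[-5mm]
\begin{itemize}
\item The dimension is fixed while $n\to\infty$, and $\beta$ is arbitrary. In particular $\chi<1/3$ for all large $d$, so the one-dimensional exponents do not persist in every dimension.
\item The power $1/6$ is not expected to be optimal. The theorem says nothing new in small dimensions, and it does not decide whether $\chi$ vanishes for some finite $d$.
\item The proof uses that the disorder is Gaussian and invariant under shears. It does not cover the nearest-neighbour polymer on $\Z^d$.
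\end{itemize}
\end{rem}

Small fluctuations of the free energy leave the polymer little reason to travel far, a principle which goes back to Newman and Piza~\cite{NP95}. Our second result shows that the wandering exponent also converges to its mean-field value.

\begin{thm}\label{wander}
For all $d$, $\kappa$ and $\beta$ there exists $K<\infty$ such that, for all $n\ge1$,
\[ dn\le\E\,\mu_n\big[|S_n|^2\big]\le\E\,\mu_n\Big[\max_{t\le n}|S_t|^2\Big]\le K\,n^{1+\chi_d}. \]
\end{thm}

A characteristic feature of the tree is \emph{freezing}: if $\beta$ exceeds the critical value $\beta_{\rm c}$, then $\frac1n\log\E Z_n^m\to m\phi(\beta)$ for all $0<m\le\beta_{\rm c}/\beta$. In $\R^d$ this identity holds up to a high power of $m$. We obtain a rate of convergence for the free energy at the same time.

\begin{thm}\label{freeze}
For all $d$, $\kappa$ and $\beta$ there exists $K<\infty$ such that
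\begin{itemize}
\item[(a)] for all $n\ge2$ we have $0\le n\phi(\beta)-\E\log Z_n\le K\,n^{\chi_d}\log n$;
\item[(b)] for all sufficiently small $m>0$,
\[ 0\le\limsup_{n\to\infty}\frac1n\log\E Z_n^m-m\phi(\beta)\le K\,m^{1/\chi_d}\log(1/m). \]
\end{itemize}
\end{thm}

The idea behind Theorem~\ref{main} is the following. If the law of the disorder is tilted by $Z_n^m$, shear invariance shows that the polymer has diffusivity at most $1/m$. Equality would mean that the polymer is locked to a favourable region created by the tilt. In high dimensions the bound for a slightly larger exponent can be carried over to the exponent $m$ in a typical direction, so the inequality is strict. Two polymers which are pulled in opposite directions then come apart on one of any three well separated time intervals. There they see independent disorder, which allows us to replace $m$ by $m/2$ on that interval. Repeating this, we compare $\E Z_n^m$ with $(\E Z_n^{m/2})^2$. The comparison of a path with a displaced copy of itself is familiar from the work of Chatterjee~\cite{Ch13} and Auffinger and Damron~\cite{AD14} on the relation $\chi=2\xi-1$. The nested fractional moments we use are of the type found in Guerra's bound~\cite{Gu03}.
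\smallskip

The paper is organised as follows. Section~\ref{prelim} collects three facts which hold in every dimension. In Section~\ref{change} we set up the induction and study the polymer under a family of tilted measures. The separation of two polymers is proved in Section~\ref{separate} and used in Section~\ref{fluct} to obtain Theorem~\ref{main}. Theorems~\ref{wander} and~\ref{freeze} are deduced in Section~\ref{conseq}.

\section{Preliminaries}\label{prelim}

Throughout, $C$ and $c$ denote positive absolute constants, whereas $K$ may depend on $d$, $\kappa$ and $\beta$. Their values may change from line to line. If $W$ is a finite union of time intervals, $\E_W$ denotes integration over the disorder in $W\times\R^d$, with the remaining disorder held fixed.

The induction requires general boundary conditions. For a probability measure $\nu$ on $\R^d\times\R^d$, let $\mathbf P^\nu_n$ be the law of the path obtained by sampling $(S_0,S_n)$ from $\nu$ and joining these points by a Brownian bridge. Let $Z=Z^\nu_n$ and $\mu=\mu^\nu_n$ be the associated partition function and polymer measure, and put
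\[ X=\log Z-\E\log Z,\qquad \Lambda(m)=\Lambda^\nu_n(m)=\log\E\,e^{mX}. \]
The model of the introduction, which we call the \emph{free} polymer, is a special case.

The second and third inequality of the next lemma come from a convexity property due to Chen~\cite{Ch23}. We include the short proof.

\begin{lemma}\label{convex}
For all $\nu$, $m\ge0$ and $t\in[0,1]$,
\[ \Lambda(m)\le\tfrac12\beta^2\|\kappa\|_2^2\,n\,m^2,\qquad \Lambda(tm)\le t^2\Lambda(m),\qquad \Lambda(-m)\le\Lambda(m). \]
\end{lemma}

\begin{proof}
Expand $\V$ in an orthonormal basis. The conditional expectation of $X$ given the first $k$ coefficients is a convex function $f$ of a standard Gaussian vector, with Lipschitz constant $\beta\|\kappa\|_2\sqrt n$. Gaussian concentration gives the first inequality for $f$, and also the uniform integrability needed to let $k\to\infty$. We may therefore assume $X=f(\mathsf B_1)$, where $\mathsf B$ is a Brownian motion in $\R^k$.

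The function $\alpha(m)=\Lambda(m)/m$ is smooth on $\R$ with $\alpha(0)=0$. By the Bou\'e--Dupuis formula~\cite{BD98}, $\log\E\,e^{g(\mathsf B_1)}=\sup_v\E[g(\mathsf B_1+\int_0^1v)-\frac12\int_0^1|v|^2]$ for Lipschitz functions $g$, where $v$ runs over adapted square integrable drifts. Hence, for $m>0$,
\begin{align*}
\alpha(m)&=\sup_v\E\Big[f\Big(\mathsf B_1+m\int_0^1v\Big)-\frac m2\int_0^1|v|^2\Big],\\
\alpha(-m)&=\inf_v\E\Big[f\Big(\mathsf B_1+\int_0^1v\Big)+\frac1{2m}\int_0^1|v|^2\Big].
\end{align*}
The first expression is a supremum of convex functions of $m$. The second is an infimum over $v$ of a function which is jointly convex in $(v,m)$. Thus $\alpha$ is convex on both half-lines and, being smooth, on $\R$. This gives $\alpha(tm)\le t\alpha(m)$ and $\alpha(m)+\alpha(-m)\ge0$, which are the remaining claims.
\end{proof}

Bounds on $\Lambda$ add up over disjoint time intervals.

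\begin{lemma}\label{subadd}
Let $m>0$ and suppose that $\Lambda^{\nu'}_\ell(m)\le\Lambda^*$ for all $\nu'$ supported on $\{(x,y)\colon|y-x|\le R\}$. Let $W\subset[0,n]$ be a union of $k$ disjoint intervals of length $\ell$. Let $A$ be the set of paths whose increment over each of these intervals has norm at most $R$, and assume $\mathbf P^\nu_n(A)>0$. Then
\[ \E_W\big[(Z\mu(A))^m\big]\le\exp\big(k\Lambda^*+m\,\E_W\log Z\big). \]
\end{lemma}

\begin{proof}
Denote the intervals by $I_1,\dots,I_k$ and let $F=\log(Z\mu(A))$. Under $\mathbf P^\nu_n$, given the path outside the interior of $I_j$, the path on $I_j$ is a Brownian bridge. So, given the disorder outside $I_j\times\R^d$, the variable $e^F$ is a constant multiple of a partition function of length $\ell$ with a boundary condition $\nu'$ as in the statement. Therefore $\E_{I_j}\exp(m(F-\E_{I_j}F))\le e^{\Lambda^*}$. By Jensen's inequality, also $\E_{I_j}e^{mD_j}\le e^{\Lambda^*}$ for $D_j=\E_{I_{j+1}}\cdots\E_{I_k}(F-\E_{I_j}F)$. Since $\sum_jD_j=F-\E_WF$, integrating over $I_k,\dots,I_1$ in this order gives $\E_We^{mF}\le\exp(k\Lambda^*+m\E_WF)$. Finally $F\le\log Z$.
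\end{proof}

We now turn to shear invariance. Let $z\colon[0,n]\to\R^d$ be continuous and piecewise linear with $z_0=z_n=0$, and write $(z,S)=\int\dot z\cdot dS$ and $\|z\|^2=\int|\dot z|^2$. Let $\theta_z$ be the map which translates the disorder at time $t$ by $-z_t$, so that $H_n(S)\circ\theta_z=H_n(S+z)$. This map preserves $\p$ and commutes with every $\E_W$. By the Cameron--Martin formula,
\begin{equation}\label{CM}
Z\circ\theta_z=Z\,\mu\big[e^{(z,S)}\big]\,e^{-\|z\|^2/2}.
\end{equation}
A \emph{mode} is a functional $B(S)=\int\dot\psi\,dS\in\R^d$, where $\psi$ is real valued, continuous and piecewise linear, with $\psi_0=\psi_n=0$ and $\int\dot\psi^2\le1$. For example, for $0\le s<t\le n$ there is a mode $B$ with
\begin{equation}\label{incr}
S_t-S_s=\frac{t-s}n\,(S_n-S_0)+\sqrt{t-s}\;B.
\end{equation}
For the free polymer the conditions $z_n=0$ and $\psi_n=0$ can be dropped, both in~\eqref{CM} and in the next lemma. For $0<m\le1$, define a joint law of disorder and path by
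\[ \Q^m(d\V,dS)=\frac{Z^m}{\E Z^m}\,\p(d\V)\,\mu(dS). \]
As $x^m\ge x$ on $[0,1]$, every set $A$ of paths satisfies
\begin{equation}\label{trunc}
\E\big[(Z\mu(A))^m\big]\ge\Q^m(A)\,\E Z^m.
\end{equation}

\begin{lemma}\label{shear}
For $0<m\le1$, every mode $B$, all $v\in\R^d$ and $0\le s<1/2$,
\[ \Q^m\big[e^{v\cdot B}\big]\le e^{|v|^2/(2m)}\qquad\mbox{and}\qquad \Q^m\big[e^{sm|B|^2}\big]\le(1-2s)^{-d/2}. \]
\end{lemma}

\begin{proof}
By Jensen's inequality and~\eqref{CM},
\[ \E\big[Z^m\mu[e^{m(z,S)}]\big]\le\E\big[(Z\mu[e^{(z,S)}])^m\big]=e^{m\|z\|^2/2}\,\E Z^m. \]
Taking $z=\psi v/m$ gives the first bound. For the second, put $v=\sqrt{2sm}\,\gamma$ and integrate over a standard Gaussian vector $\gamma$.
\end{proof}

\section{Changes of measure in high dimensions}\label{change}

\subsection{The induction over scales}

Let $C_1,C_2$ be large absolute constants. We fix $C_2$ in Section~\ref{separate}, independently of $C_1$, and then $C_1$ in Section~\ref{fluct}. Put
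\[ \eta=C_1d^{-1/6},\qquad L=\frac{\eta^2d}{200},\qquad M=\lceil C_2\eta^{-2}\rceil, \]
and assume that $d$ is so large that $\eta\le1/9$ and $L\ge5$. Define $\chi_d$ by $2^{-\chi_d}=1-\eta$, so that $\chi_d\le2\eta$. Let $J$ be the least integer with $(1-\eta)^J\le1/4$. Then $5\le J\le2/\eta$ and $(1-\eta)^J\ge1/8$. For a number $\sigma_0\ge\max\{1,r^2\}$ set
\[ \sigma(n)=\sigma_0\,n^{\chi_d},\qquad R_n=\sqrt{512\,d\,\sigma(n)\,n}. \]
We call $\nu$ \emph{admissible for $n$} if it is supported on $\{(x,y)\colon|y-x|\le R_n\}$. The following statement is the core of the paper.

\begin{prop}\label{core}
If $\sigma_0$ is large enough, depending on $d$, $\kappa$ and $\beta$, then
\[ \Lambda^\nu_n\big(1/\sigma(n)\big)\le L\qquad\mbox{for all real $n\ge1$ and all $\nu$ admissible for $n$.} \]
\end{prop}

By the first bound of Lemma~\ref{convex} we can fix $\sigma_0$ such that the claim holds for $1\le n\le2^JM$. Until the proof is completed in Section~\ref{fluct}, we fix $n>2^JM$ and a measure $\nu$ admissible for $n$, and we \emph{assume that the claim holds for all lengths in $[1,n/2]$}. We abbreviate
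\[ \sigma=\sigma(n/2),\qquad m'=\frac1\sigma,\qquad m=\frac1{\sigma(n)}=(1-\eta)m'. \]
Our goal is $\Lambda(m)\le L$. We start with a weaker bound at the larger exponent $m'$.

\begin{lemma}\label{apriori}
We have $\Lambda(m')\le3L$.
\end{lemma}

\begin{proof}
Let $A$ be the set of paths whose increments over the two halves of $[0,n]$ have norm at most $R_{n/2}$. These increments equal $\frac12(S_n-S_0)\pm\frac12\sqrt n\,B$ for a mode $B$. Since $\eta\le1/9$, we have $\frac12R_n\le\frac34R_{n/2}$, and so $|B|^2>64\,d\sigma$ outside $A$. Lemma~\ref{shear} with $s=1/4$ gives $\Q^{m'}(A)\ge1-2^{d/2}e^{-16d}\ge1/2$. Now~\eqref{trunc}, Lemma~\ref{subadd} and the induction hypothesis yield $\Lambda(m')\le2L+\log2$.
\end{proof}

\subsection{Mixed norms}

For a finite union of intervals $W\subset[0,n]$ and a function $Y\ge0$ of the disorder, define
\[ N_W(Y)=\E\big[(\E_WY^2)^{1/2}\big]. \]
This is a mixed $L^1(L^2)$ norm. It is monotone in $Y$ and satisfies Minkowski's inequality.

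\begin{lemma}\label{norm}\ \\[-5mm]
\begin{itemize}
\item[(i)] $N_W(Y\circ\theta_z)=N_W(Y)$, and $N_W(Y)\le N_{W'}(Y)$ if $W\subset W'$.
\item[(ii)] $N_W(\sqrt{Y_1Y_2})\le\sqrt{N_W(Y_1)\,N_W(Y_2)}$.
\item[(iii)] Let $I\subset W$ be an interval and $T\subset\R^d$ a Borel set. If $Y_1$ does not depend on the disorder in $I\times T^{\rm c}$, and $Y_2$ does not depend on the disorder in $I\times T$, then
\[ N_W(\sqrt{Y_1Y_2})\le\sqrt{N_{W\setminus I}(Y_1)\,N_{W\setminus I}(Y_2)}. \]
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the properties of $\theta_z$ and Jensen's inequality, and (ii) from two applications of the Cauchy--Schwarz inequality. For (iii), let $\bar Y_j=(\E_{W\setminus I}Y_j^2)^{1/2}$. Given the disorder outside $W\times\R^d$, the variables $\bar Y_1$ and $\bar Y_2$ are independent. Hence
\[ \E_W[Y_1Y_2]\le\E_I[\bar Y_1\bar Y_2]=\E_I\bar Y_1\cdot\E_I\bar Y_2. \]
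Taking square roots and expectations, and using Cauchy--Schwarz once more, we obtain the bound $(\E\bar Y_1\,\E\bar Y_2)^{1/2}$, as claimed.
\end{proof}

From now on $Y$ denotes the particular function $Y=e^{mX/2}$. The norms interpolate between
\begin{equation}\label{ends}
N_{[0,n]}(Y)=e^{\Lambda(m)/2}\qquad\mbox{and}\qquad N_\emptyset(Y)=e^{\Lambda(m/2)}\ge1.
\end{equation}
With each $W$ we associate the probability measure
\[ \Q_W(d\V,dS)=\frac{Y^2\,(\E_WY^2)^{-1/2}}{N_W(Y)}\;\p(d\V)\,\mu(dS). \]
If $g\ge0$ is a function of the disorder and $\mathcal F$ is generated by the disorder outside $W\times\R^d$, then
\begin{equation}\label{normQ}
N_W(Yg)=N_W(Y)\;\Q_W\big[\Q_W[g^2\,|\,\mathcal F]^{1/2}\big]\le N_W(Y)\;\Q_W[g^2]^{1/2}.
\end{equation}

\subsection{The polymer in a random direction}

We next transfer Lemma~\ref{shear} from $\Q^{m'}$ to $\Q_W$.

\begin{lemma}\label{transfer}
For every $W$, every mode $B$ and $0\le s<1/4$,
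\[ \Q_W\big[e^{s|B|^2/\sigma}\big]\le e^{3L}(1-4s)^{-d/4}. \]
In particular, $\Q_W[e^{|B|^2/(8\sigma)}]\le e^d$.
\end{lemma}

\begin{proof}
Let $D$ be the density of $\Q_W$ with respect to $\Q^{m'}$, and let $p=(2m-m')/m\in(0,1)$. Using $N_W(Y)\ge1$ and then Jensen's inequality twice,
\[ \Q^{m'}[D^2]\le e^{\Lambda(m')}\,\E\Big[\frac{e^{pmX}}{\E_We^{mX}}\Big]
\le e^{\Lambda(m')}\,\E\big[(\E_We^{mX})^{p-1}\big]\le e^{\Lambda(m')+\Lambda(m-m')}. \]
By Lemmas~\ref{convex} and~\ref{apriori} this is at most $e^{6L}$. The claim follows from the Cauchy--Schwarz inequality and Lemma~\ref{shear}.
\end{proof}

The next lemma is the point where the high dimension is used. Because $L$ is much smaller than $d$, the factor $e^{3L}$ almost disappears when we project on a random direction. Let $u$ be uniformly distributed on the unit sphere of $\R^d$, independently of everything else, and write $\mathsf E_u$ for its expectation. We denote by $\osc_I$ the oscillation of a function on an interval~$I$.

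\begin{lemma}\label{direction}
For every $W$ the following hold.
\begin{itemize}
\item[(a)] If $B$ is a mode and $\lambda^2\sigma\le\eta d/10$, then
\[ \mathsf E_u\Q_W\big[e^{\lambda u\cdot B}\big]\le\exp\big(\tfrac12(1+\tfrac\eta2)\,\sigma\lambda^2\big). \]
\item[(b)] If $I\subset[0,n]$ is an interval of length $\delta$, then for all $w>0$,
\[ \mathsf E_u\Q_W\big\{\osc_I(u\cdot S)>w\big\}\le C\exp\big(-c\,w^2/(\sigma\delta)\big). \]
\end{itemize}
\end{lemma}

\begin{proof}
We use the standard inequality $\mathsf E_ue^{u\cdot v}\le e^{|v|^2/(2d)}$ for $v\in\R^d$.

(a) Let $s_0=\eta/20$. Since $-\log(1-x)\le x+x^2$ for $0\le x\le1/2$, Lemma~\ref{transfer} and the definition of $L$ give
\[ \log\Q_W\big[e^{s_0|B|^2/\sigma}\big]\le3L+ds_0(1+4s_0)=ds_0\,(1+\tfrac\eta2). \]
The left hand side in (a) is at most $\Q_W[e^{s|B|^2/\sigma}]$ with $s=\lambda^2\sigma/(2d)\le s_0$. By Jensen's inequality with exponent $s/s_0$, this is at most $\exp(ds(1+\frac\eta2))$.

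(b) For $0\le s<t\le n$ put $\Delta=(S_t-S_s)/\sqrt{\sigma(t-s)}$. By~\eqref{incr} and admissibility, $|\Delta|^2\le2|B|^2/\sigma+Cd$ for a mode $B$. Hence $\Q_W[e^{|\Delta|^2/16}]\le e^{Cd}$. It follows that
\[ \mathsf E_u\Q_W\big[e^{\lambda u\cdot\Delta}\big]\le e^{C\lambda^2}\qquad\mbox{for all }\lambda\in\R. \]
Indeed, for $\lambda^2\le d/8$ we argue as in (a), and for $\lambda^2>d/8$ we use $|\lambda||\Delta|\le4\lambda^2+|\Delta|^2/16$. So the continuous real process $u\cdot S$ has sub-Gaussian increments with variance parameter $C\sigma|t-s|$, and (b) is the usual chaining bound for such a process.
\end{proof}

\section{Separation of two polymers}\label{separate}

We now show that one of any three well separated intervals can be removed from $W$ at a moderate cost.

\begin{prop}\label{remove}
Let $\delta\ge1$ and let $I_i=[t_i,t_i+\delta)$, $i=1,2,3$, be subintervals of $W$ with $t_2-t_1\ge M\delta$ and $t_3-t_2\ge M\delta$. Then there exists $i\in\{1,2,3\}$ such that
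\[ N_W(Y)\le e^{C/\eta}\,N_{W\setminus I_i}(Y). \]
\end{prop}

\begin{proof}
Let $\tau=\min\{t_2-t_1,t_3-t_2\}$. Let $\psi\ge0$ be the tent function supported on $[t_1,t_3]$ with apex at $t_2$ and $\int\dot\psi^2=1$, and let $B$ be the associated mode. The squares of the two slopes of $\psi$ add up to at most $1/\tau$. Therefore
\begin{equation}\label{tent}
|\dot\psi|\le\frac1{\sqrt\tau},\qquad B(S)=\sum_{i=1}^3c_iS_{t_i}\quad\mbox{with}\quad\sum_{i=1}^3|c_i|\le\frac3{\sqrt\tau}.
\end{equation}
Define $a,w>0$ by
\[ ma^2=\frac{100}\eta,\qquad w=\frac{\eta a\sqrt\tau}{200}. \]
For a unit vector $u$ let $z=a\psi u$, and put $Y_\pm=Y\circ\theta_{\pm z}$ and $\mu_\pm=\mu\circ\theta_{\pm z}$. We abbreviate $N=N_W(Y)$. As $\mu[e^{(z,S)}]\,\mu[e^{-(z,S)}]\ge1$ and $\|z\|=a$, formula~\eqref{CM} gives $\sqrt{Y_+Y_-}\ge e^{-ma^2/4}\,Y$. Hence
\begin{equation}\label{mass}
N_W\big(\sqrt{Y_+Y_-}\big)\ge e^{-ma^2/4}N.
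\end{equation}

Given the disorder, let $(U,U')$ have law $\mu_+\otimes\mu_-$. In the original disorder these two polymers run along the paths $U+z$ and $U'-z$. We introduce three exceptional events for the disorder,
\begin{align*}
G_0&=\Big\{\mu_+\otimes\mu_-\big\{u\cdot B(U')-u\cdot B(U)\ge(2-\tfrac\eta8)a\big\}>\tfrac14\Big\},\\
G_\pm&=\Big\{\mu_\pm\big\{\max_i\osc_{I_i}(u\cdot S)>w\big\}>\tfrac18\Big\},
\end{align*}
and let $G$ be the complement of their union.
\medskip

\emph{Step 1: the event $G_0$.} Let $g_\pm=\mu_\pm[e^{\mp ma\,u\cdot B/2}]$. By Markov's inequality,
\[ \1_{G_0}\le2\exp\big(-\tfrac14ma^2(2-\tfrac\eta8)\big)\sqrt{g_+g_-}. \]
Lemma~\ref{norm}\,(i),\,(ii), inequality~\eqref{normQ} and Jensen's inequality show that
\[ N_W\big(\sqrt{Y_+g_+\,Y_-g_-}\big)\le N\,\Big(\Q_W\big[e^{-ma\,u\cdot B}\big]\,\Q_W\big[e^{ma\,u\cdot B}\big]\Big)^{1/4}. \]
We have $(ma)^2\sigma\le100/\eta\le\eta d/10$, because $L\ge5$, so Lemma~\ref{direction}\,(a) applies with $\lambda=\pm ma$. Moreover $(1+\frac\eta2)m\sigma=(1+\frac\eta2)(1-\eta)\le1-\frac\eta2$. By H\"older's inequality the average of the right hand side over $u$ is therefore at most $N\exp(\frac14ma^2(1-\frac\eta2))$. Altogether,
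\begin{equation}\label{step1}
\mathsf E_uN_W\big(\sqrt{Y_+Y_-}\,\1_{G_0}\big)\le2e^{-3\eta ma^2/32}\,e^{-ma^2/4}N\le\tfrac14\,e^{-ma^2/4}N.
\end{equation}

\emph{Step 2: the events $G_\pm$.} By Lemma~\ref{norm}\,(i),\,(ii), inequality~\eqref{normQ} and Markov's inequality,
\[ N_W\big(\sqrt{Y_+Y_-}\,\1_{G_\pm}\big)\le N\,\Big(8\,\Q_W\big\{\max_i\osc_{I_i}(u\cdot S)>w\big\}\Big)^{1/4}. \]
Since $\tau\ge M\delta$ and $1/\sigma\ge m$, we have $w^2/(\sigma\delta)\ge C_2\,ma^2/200^2$. Also $ma^2\ge1$. The constants in Lemma~\ref{direction}\,(b) do not depend on $C_1$ or $C_2$, so we can fix $C_2\ge400$ such that
\begin{equation}\label{step2}
\mathsf E_uN_W\big(\sqrt{Y_+Y_-}\,\1_{G_\pm}\big)\le\tfrac18\,e^{-ma^2/4}N.
\end{equation}
By~\eqref{mass}, \eqref{step1} and~\eqref{step2} there is a deterministic unit vector $u$, which we now fix, with
\begin{equation}\label{good}
N_W\big(\sqrt{Y_+Y_-}\,\1_G\big)\ge\tfrac12\,e^{-25/\eta}N.
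\end{equation}

\emph{Step 3: geometry on the event $G$.} On $G$, with $\mu_+\otimes\mu_-$-probability at least $1/2$, both $u\cdot U$ and $u\cdot U'$ oscillate by at most $w$ on each $I_i$, and the paths $S=U+z$ and $S'=U'-z$ satisfy
\[ u\cdot B(S)-u\cdot B(S')=2a+u\cdot B(U)-u\cdot B(U')>\frac{\eta a}8. \]
Consider such a pair. By~\eqref{tent} there is an index $i$ with
\[ |u\cdot S_{t_i}-u\cdot S'_{t_i}|>\frac{\eta a\sqrt\tau}{24}\ge8w. \]
On $I_i$ the function $u\cdot z$ varies by at most $a\delta/\sqrt\tau\le a\sqrt\tau/M\le w$. Furthermore $r\le w$, because $w^2=\eta\tau\sigma(n)/400\ge\sigma_0\ge r^2$. Consequently, whenever $t\in I_i$ and $|x-S_t|\le r$, the number $u\cdot x$ lies within $3w$ of $u\cdot S_{t_i}$. The same holds for $S'$. During $I_i$ the two polymers therefore use the disorder in two slabs of width $6w$, whose distance is greater than $2w$.
\medskip

\emph{Step 4: decoupling.} Colour the slabs $\{x\colon jw\le u\cdot x<(j+1)w\}$, $j\in\Z$, red or blue by fair coin tosses, independently of the disorder. Write $\mathsf E_{\rm col}$ for the average over the colouring. Call a path \emph{red on $I_i$} if the closed ball of radius $r$ around its position is red at all times in $I_i$, and define \emph{blue on $I_i$} likewise. Put
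\[ p_{+,i}=\mu_+\{U+z\mbox{ is red on }I_i\},\qquad p_{-,i}=\mu_-\{U'-z\mbox{ is blue on }I_i\}. \]
Each of the two slabs found in Step 3 meets at most eight slabs of the colouring, and no slab of the colouring meets both. Hence
\[ \sum_{i=1}^3\mathsf E_{\rm col}[p_{+,i}\,p_{-,i}]\ge2^{-17}\qquad\mbox{on }G. \]
Let $Y_{\pm,i}=Y_\pm\,p_{\pm,i}^{m/2}\le Y_\pm$. As $x^{m/4}\ge x$ on $[0,1]$, we obtain
\[ \sqrt{Y_+Y_-}\,\1_G\le2^{17}\sum_{i=1}^3\mathsf E_{\rm col}\sqrt{Y_{+,i}\,Y_{-,i}}. \]
Up to a deterministic factor, $Y_{+,i}$ equals
\[ \Big(\int e^{\beta H_n(U+z)}\,\1\{U+z\mbox{ is red on }I_i\}\,\mathbf P^\nu_n(dU)\Big)^{m/2}. \]
For a fixed colouring it therefore does not depend on the disorder in the blue part of $I_i\times\R^d$. Similarly $Y_{-,i}$ does not depend on the red part. Minkowski's inequality and Lemma~\ref{norm}\,(iii),\,(i) now give
\[ N_W\big(\sqrt{Y_+Y_-}\,\1_G\big)\le2^{17}\sum_{i=1}^3\sqrt{N_{W\setminus I_i}(Y_+)\,N_{W\setminus I_i}(Y_-)}=2^{17}\sum_{i=1}^3N_{W\setminus I_i}(Y). \]
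Together with~\eqref{good} this proves the proposition.
\end{proof}

\section{Fluctuations of the free energy}\label{fluct}

Repeated use of Proposition~\ref{remove} reduces $[0,n]$ to a few short intervals, where the induction hypothesis is stronger than we need. Let $\ell=2^{-J}n\in[1,n/2]$. By the choice of $J$,
\begin{equation}\label{ratio}
\tfrac18\,\sigma(n)\le\sigma(\ell)\le\tfrac14\,\sigma(n).
\end{equation}

\begin{lemma}\label{reduce}
There is a set $W^*\subset[0,n]$, which is a union of at most four intervals of the form $[i\ell,(i+1)\ell)$ with $i\in\Z$, such that
\[ N_{[0,n]}(Y)\le\exp(C\eta^{-4})\,N_{W^*}(Y). \]
\end{lemma}

\begin{proof}
For $0\le j\le J$ let $\delta_j=2^{-j}n/M\ge1$, and call the intervals $[i\delta_j,(i+1)\delta_j)$, $i\in\Z$, the \emph{cells of generation $j$}. We start with $W=[0,n)$, which consists of $M$ cells of generation $0$.

In generation $j$, as long as $W$ contains three cells whose left endpoints have mutual distance at least $M\delta_j$, we remove one of them according to Proposition~\ref{remove}. When this is no longer possible, $W$ is covered by two intervals of length $M\delta_j$. Indeed, let the first interval start at the leftmost cell of $W$, and the second at the leftmost cell not covered by the first. A cell not covered by either would complete a triple. At this point $W$ consists of at most $2M$ cells of generation $j$, hence of at most $4M$ cells of generation $j+1$, and we pass to the next generation.

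After generation $J$ we have made at most $4M(J+1)\le C\eta^{-3}$ removals, each at the cost of a factor $e^{C/\eta}$. The remaining set is covered by two intervals of length $M\delta_J=\ell$, and thus by a set $W^*$ of the required form. We conclude with Lemma~\ref{norm}\,(i).
\end{proof}

\begin{lemma}\label{bottom}
We have $N_{W^*}(Y)\le4e^{L/8}N_\emptyset(Y)$.
\end{lemma}

\begin{proof}
Let $A$ be the set of paths whose increment over each of the intervals forming $W^*$ has norm at most $R_\ell$. We decompose such an increment as in~\eqref{incr}. By~\eqref{ratio} and $J\ge5$, the first term has norm at most $\frac\ell nR_n\le2^{(3-J)/2}R_\ell\le\frac12R_\ell$. So the constraint can fail only if the corresponding mode satisfies $|B|^2>R_\ell^2/(4\ell)\ge16\,d\sigma$. Lemma~\ref{transfer} gives $\Q_{W^*}(A^{\rm c})\le4e^{-d}$, and by~\eqref{normQ},
\[ N_{W^*}\big(Y\1\{\mu(A)<\tfrac12\}\big)\le(8e^{-d})^{1/2}N_{W^*}(Y)\le\tfrac12N_{W^*}(Y). \]
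It follows that $N_{W^*}(Y)\le4N_{W^*}(Y\mu(A)^{m/2})$.

By the induction hypothesis, Lemma~\ref{convex} and~\eqref{ratio}, we have $\Lambda^{\nu'}_\ell(m)\le L/16$ for all $\nu'$ admissible for $\ell$. Lemma~\ref{subadd} with $k\le4$ and Jensen's inequality yield
\[ \big(\E_{W^*}[Y^2\mu(A)^m]\big)^{1/2}\le e^{L/8}\exp\big(\tfrac m2\,\E_{W^*}X\big)\le e^{L/8}\,\E_{W^*}Y. \]
Taking expectations finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{core}]
Combining~\eqref{ends} with Lemmas~\ref{reduce} and~\ref{bottom}, we find
\[ \tfrac12\Lambda(m)\le C\eta^{-4}+\tfrac18L+\Lambda(m/2). \]
By Lemma~\ref{convex} we have $\Lambda(m/2)\le\frac14\Lambda(m)$, and hence
\[ \Lambda(m)\le C\eta^{-4}+\tfrac12L, \]
where $C$ does not depend on $C_1$. Since $L=C_1^6\,\eta^{-4}/200$, we can fix the absolute constant $C_1$ so large that the right hand side is at most $L$. This completes the induction.
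\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The conditions $\eta\le1/9$ and $L\ge5$ exclude only finitely many dimensions. For these we take $\chi_d=1/2$, use Lemma~\ref{convex}, and enlarge the constant $C$ in the theorem. In all other dimensions $\chi_d\le2\eta=2C_1d^{-1/6}$.

The boundary condition of the pinned polymer is admissible, so Proposition~\ref{core} applies to it directly. For the free polymer let $m=1/\sigma(n)$ and $A=\{|S_n|\le R_n\}$. Lemma~\ref{shear}, applied to $B=S_n/\sqrt n$, gives $\Q^m(A)\ge1/2$. By~\eqref{trunc}, Lemma~\ref{subadd} with $k=1$, and Proposition~\ref{core}, we get $\Lambda(m)\le L+\log2$. In both cases Lemma~\ref{convex} gives the same bound for $\Lambda(-m)$, so that $\E\,e^{|X|/\sigma(n)}\le4e^L$ for all $n\ge1$. The theorem follows by Jensen's inequality.
\end{proof}

\section{Wandering and freezing}\label{conseq}

In this section we work with the free polymer in an arbitrary dimension. By Theorem~\ref{main} we can choose $\sigma_0\ge1$ such that, with $\sigma(n)=\sigma_0n^{\chi_d}$,
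\begin{equation}\label{conc}
\E\exp\big(|\log Z_n-\E\log Z_n|/\sigma(n)\big)\le2\qquad\mbox{for all }n\ge1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{wander}]
Let $m=1/\sigma(n)$ and $0\le s<t\le n$. The Cauchy--Schwarz inequality, Lemma~\ref{shear} for $B=(S_t-S_s)/\sqrt{t-s}$, and~\eqref{conc} give
\[ \E\,\mu_n\Big[\exp\Big(\frac{|S_t-S_s|^2}{8\sigma(n)(t-s)}\Big)\Big]\le\big(2^{d/2}\,\E Z_n^m\;\E Z_n^{-m}\big)^{1/2}\le K. \]
By chaining, $\E\,\mu_n[\max_{t\le n}|S_t|^2]\le Kn\sigma(n)$.

For the lower bound, apply~\eqref{CM} with $z_t=tv$ to get $\E\log\mu_n[e^{v\cdot S_n}]=n|v|^2/2$. By Jensen's inequality, $\E\,\mu_n[\cosh(v\cdot S_n)]\ge e^{n|v|^2/2}$. Letting $v\to0$ along each coordinate axis shows that every coordinate of $S_n$ has second moment at least $n$.
\end{proof}

For Theorem~\ref{freeze} we use that fractional moments are almost submultiplicative. Deducing a rate of convergence from concentration follows Alexander's approach, see~\cite{AZ13}.

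\begin{lemma}\label{cut}
Let $k,n\ge2$ and $m=1/\sigma(k)$. Then $\E Z_{k+n-1}^m\le k^K\,\E Z_k^m\;\E Z_n^m$.
\end{lemma}

\begin{proof}
Let $q_t$ be the heat kernel and $\square_i=i+[0,1)^d$ for $i\in\Z^d$. Let $Z'(y)$ be the partition function of the free polymer on the time interval $[k+1,k+n-1]$, started at $y$. For $x\in\square_i$ we have $q_1(y-x)\le Kq_2(y-i)$. Integrating out the disorder in $[k,k+1]\times\R^d$ therefore gives
\[ \E_{[k,k+1]}Z_{k+n-1}\le K\sum_{i\in\Z^d}Z_k\,\mu_k\{S_k\in\square_i\}\,\hat Z_i,\qquad\hat Z_i=\int q_2(y-i)\,Z'(y)\,dy. \]
The variable $\hat Z_i$ is independent of the disorder up to time $k$. It has the law of the partition function $\hat Z$ of length $n$ in which the disorder on $[0,2]$ is switched off. By Jensen's inequality $\E_{[0,2]}\log Z_n\ge\log\hat Z$, and hence $\E\hat Z_i^m\le\E Z_n^m$. As $x\mapsto x^m$ is concave and subadditive, we obtain
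\[ \E Z_{k+n-1}^m\le K\,\E Z_k^m\;\E Z_n^m\sum_{i\in\Z^d}\big(\Q^m\{S_k\in\square_i\}\big)^m, \]
where $\Q^m$ refers to the polymer of length $k$. The first bound of Lemma~\ref{shear} gives $\Q^m\{S_k\in\square_i\}\le\exp(-m\operatorname{dist}(0,\square_i)^2/(2k))$. So the sum is at most $K(\sigma(k)\sqrt k)^d$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{freeze}]
Fix a real number $k\ge2$ and let $m=1/\sigma(k)$. By Jensen's inequality, iteration of Lemma~\ref{cut}, and~\eqref{conc},
\[ m\phi(\beta)\le\limsup_{n\to\infty}\frac1n\log\E Z_n^m\le\frac{m\,\E\log Z_k+K\log k}{k-1}. \]
Comparing the outer terms gives $\E\log Z_k\ge(k-1)\phi(\beta)-K\sigma(k)\log k$. Together with $\E\log Z_k\le k\phi(\beta)$ this proves (a). Inserting the latter bound on the right hand side shows that the middle term exceeds $m\phi(\beta)$ by at most $Kk^{-1}\log k$. For small $m$ we choose $k=(\sigma_0m)^{-1/\chi_d}$, and (b) follows.
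\end{proof}

\end{document}
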